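\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{proposition}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}

\begin{document}
\title[Monodromy groups and accessory parameters]{Monodromy groups of rigid local systems and the number of accessory parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider local systems of rank $n$ on a punctured Riemann surface whose algebraic monodromy group has an irreducible identity component. We prove that, for large $n$, either the Lie algebra of the projective monodromy group is $\mathfrak{sl}_n$, $\mathfrak{sp}_n$ or $\mathfrak{so}_n$, or the local system has at least $c\,n^{3/2}$ accessory parameters. The constant $c>0$ is absolute and the exponent $3/2$ is optimal. It follows that only finitely many non-classical irreducible Lie algebras arise from rigid local systems. As a further application we extend the Beukers--Heckman description of hypergeometric monodromy groups to all rigid local systems of large rank. Such a local system is a direct image, or has finite projective monodromy, or is the tensor product of a local system with classical monodromy and one of rank at most $6$ whose projective monodromy is trivial, tetrahedral, octahedral or icosahedral.
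\end{abstract}
\maketitle

\section{Introduction}

This paper relates two invariants of a local system on a punctured Riemann surface: its algebraic monodromy group and its number of accessory parameters. We show that a local system can have a non-classical monodromy group only if it moves in a large family, and we find the smallest possible order of growth of the dimension of this family. From this we determine, up to finitely many exceptions, which irreducible Lie algebras arise from rigid local systems. We first recall the two invariants.

Let $V$ be an irreducible local system of rank $n$ on the complement of $q$ points in a compact Riemann surface of genus $g$, with local monodromies $A_1,\ldots,A_q$. The moduli space of local systems with the same local conjugacy classes has dimension
\begin{equation}\label{eq:a}
a(V)=2+(2g-2)n^2+\sum_{i=1}^q\big(n^2-\dim Z(A_i)\big)
\end{equation}
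at $V$, where $Z(A_i)$ is the centralizer of $A_i$ in $GL_n(\C)$. We call $a(V)$ the number of \emph{accessory parameters}. The local system is \emph{rigid} if $g=0$ and $a(V)=0$. Equivalently, it is determined by its local conjugacy classes \cite[Theorem 1.1.2]{K2}. Katz \cite{K2} showed that every rigid local system is obtained from one of rank one by middle convolutions and rank one twists. In the language of star-shaped quivers, rigid local systems correspond to real roots \cite{CB}.

The \emph{algebraic monodromy group} $G$ is the Zariski closure of the monodromy of $V$. Beukers and Heckman \cite{BH} computed it for hypergeometric local systems. If such a system is primitive and its projective monodromy is infinite, then the derived group of the identity component $G^0$ is $SL_n$, $Sp_n$ or $SO_n$. Their argument uses the fact that one local monodromy is a pseudo-reflection, and the recognition theorems of \cite[Chapter 1]{K1} likewise depend on elements of a special shape or on special values of $n$. A general rigid local system has no such local monodromy, and Katz's algorithm does not keep track of $G$. Other groups do appear: Dettweiler and Reiter \cite{DR} found rigid local systems of rank $7$ with group $G_2$. As far as we know, the problem of describing the groups of arbitrary rigid local systems has remained open, and it was not known whether examples like $G_2$ are finite in number.

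We prove that they are. Suppose that $G^0$ acts irreducibly and that its derived group is not $SL_n$, $Sp_n$ or $SO_n$. We show that there are absolute constants $c>0$ and $n_0$ such that
\begin{equation}\label{eq:main}
a(V)\geq c\,n^{3/2}\qquad\text{whenever } n\geq n_0
\end{equation}
(see Theorem~\ref{thm:main}). There is no hypothesis on the genus, on the number of punctures or on the local monodromies, and the exponent $3/2$ cannot be improved (Example~\ref{ex:sharp}). When $G^0$ is reducible, the same bound holds with $n$ replaced by the dimension of an irreducible $G^0$-submodule (Theorem~\ref{thm:general}).

For rigid local systems we also describe the group of components. If the rank exceeds an absolute constant, then one of the following holds (Theorem~\ref{thm:rigid}):
\begin{itemize}
\item $V$ is the direct image of a rigid local system under a rational function of degree at least $2$;
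\item the projective monodromy of $V$ is finite;
\item $V=U\otimes F$, the derived group of $G^0$ is $SL(U)$, $Sp(U)$ or $SO(U)$, and $F$ has rank at most $6$ and projective monodromy $1$, $\mathfrak A_4$, $\mathfrak S_4$ or $\mathfrak A_5$.
\end{itemize}
We do not compute the constants or list the exceptions of small rank. In particular we do not decide whether $F_4$, $E_6$, $E_7$ or $E_8$ occurs. Nor do we classify the systems with finite monodromy, for which see \cite{BH,Be}.

The proof is modeled on the approach of Guralnick and Thompson \cite{GT} to finite monodromy groups of rational functions, which was completed by Frohardt and Magaard \cite{FM}. There, bounds for fixed point ratios are played against Hurwitz's constant $1/42$. Here the Riemann--Hurwitz formula is replaced by the formula of Weil \cite{W} and Scott \cite{S}. Larsen and Lubotzky \cite{LL} used that formula to estimate dimensions of representation varieties of Fuchsian groups.

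To deal with local monodromies of infinite order, including unipotent ones, we attach to each of them a probability measure on a compact group. The number $a(V)$ then becomes the integral of a character. When $G$ is not classical, this character can be compared with a second one which decays more slowly away from the identity. If $a(V)$ were small, the second character would be close to an indicator function, and this would force the monodromy to be virtually abelian.

The paper is organized as follows. Section~\ref{sec:prel} fixes notation and states the classical results that we use. In Section~\ref{sec:measures} we construct the measures and prove the comparison principle. Section~\ref{sec:char} contains the character estimates for simple groups. We prove \eqref{eq:main} in Section~\ref{sec:acc} and apply it to rigid local systems in Section~\ref{sec:rigid}.

\section{Preliminaries}\label{sec:prel}

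\subsection{Local systems and accessory parameters}
Let $C$ be a compact connected Riemann surface of genus $g$, let $D\subset C$ be a set of $q$ points, and let $j:C\setminus D\to C$ be the inclusion. Put $\pi=\pi_1(C\setminus D)$. We identify local systems with complex representations of $\pi$, and write $A_1,\ldots,A_q$ for the images of standard loops around the points of $D$. For a semisimple local system $E$, the number $h^1(E):=\dim H^1(C,j_*E)$ is given by the Euler--Poincar\'e formula
\begin{equation}\label{eq:EP}
h^1(E)=2\dim E^{\pi}+(2g-2)\dim E+\sum_{i=1}^q\codim E^{A_i}
\end{equation}
(see \cite{W,S,K2}). The fact that the right-hand side is nonnegative is Scott's inequality.

A \emph{projective local system} is a homomorphism $\pi\to PGL(V)$. It makes $\End V$ into a local system. When $V$ is irreducible we put $a(V):=h^1(\End V)$, which agrees with \eqref{eq:a}.

\subsection{Monodromy groups}\label{sec:mon}
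Let $V$ be a projective local system of rank $n\geq2$. Let $\Gamma\subset PGL(V)$ be the Zariski closure of the image of $\pi$, and let $\g\subset\mathfrak{sl}(V)$ be its Lie algebra. We say that $V$ is \emph{Lie-irreducible} if $\g$ acts irreducibly. In this case $\g$ is semisimple, and $\Gamma$ embeds in $\Aut(\g)$ by Schur's lemma. If $\g_1,\ldots,\g_k$ are the simple ideals of $\g$, then
\begin{equation}\label{eq:tensor}
V=V_1\otimes\cdots\otimes V_k,
\end{equation}
where $V_j$ is a nontrivial irreducible $\g_j$-module. The group $\Gamma$ permutes the ideals $\g_j$, and so it permutes the subalgebras $\End V_j\subset\End V$ that they generate.

An irreducible Lie subalgebra of $\mathfrak{sl}(V)$ is called \emph{classical} if it is $\mathfrak{sl}(V)$, or if it is $\mathfrak{sp}(V)$ or $\mathfrak{so}(V)$ for a nondegenerate form on $V$.

\subsection{Three classical results}
The first is the enumeration behind Hurwitz's bound for automorphism groups of curves.

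\begin{lemma}\label{lem:hurwitz}
Let $N_1,\ldots,N_q$ be positive integers and put $\kappa=2g-2+\sum_i(1-1/N_i)$. Let $\Delta$ be the quotient of $\pi$ obtained by killing the $N_i$-th power of the $i$-th loop for each $i$. In the lists below we omit those $N_i$ which equal $1$.
\begin{itemize}
\item[(i)] If $\kappa>0$, then $\kappa\geq1/42$.
\item[(ii)] If $\kappa=0$, then either $g=1$ and no $N_i$ is left, or $g=0$ and the $N_i$ are $(2,3,6)$, $(2,4,4)$, $(3,3,3)$ or $(2,2,2,2)$. The group $\Delta$ is virtually abelian.
\item[(iii)] If $\kappa<0$, then $g=0$, and either at most two $N_i$ are left or they are $(2,2,N)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. The group $\Delta$ is cyclic, dihedral, $\mathfrak A_4$, $\mathfrak S_4$ or $\mathfrak A_5$.
\end{itemize}
\end{lemma}

The second is the main step in the usual proof of Jordan's theorem. Throughout, the norm of a matrix is its Hilbert--Schmidt norm.

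\begin{lemma}[{\cite[\S36]{CR}}]\label{lem:jordan}
If $B$ and $B'$ lie in a finite group of unitary matrices, $\|B-1\|<1/2$ and $\|B'-1\|<1/2$, then $BB'=B'B$.
\end{lemma}

The third is concentration of measure on the compact classical groups.

\begin{Theorem}[{\cite{GM}, \cite[Theorem 5.17]{M}}]\label{thm:conc}
There is an absolute constant $c_0>0$ with the following property. Let $H\subset U(m)$ be the special unitary, special orthogonal or compact symplectic group, and let $f:H\to\R$ be $1$-Lipschitz. Then the set on which $f\geq\int_Hf+t$ has Haar measure at most $2e^{-c_0mt^2}$, for every $t>0$.
\end{Theorem}

\section{Local monodromies and measures}\label{sec:measures}

In this section $\Gamma$ is a complex linear algebraic group whose identity component $\Gamma^0$ is semisimple, and $K$ is a maximal compact subgroup of $\Gamma$. We fix a homomorphism $\pi\to\Gamma$ with Zariski dense image and local monodromies $A_1,\ldots,A_q$. All representations and homomorphisms of $\Gamma$ are algebraic, and Haar measures have total mass one.

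\subsection{The measure of an element}
Let $A\in\Gamma$ have Jordan decomposition $A=A_sA_u$. Let $S$ be the Zariski closure of the group generated by $A_s$, and let $S_c$ be its maximal compact subgroup. The centralizer of $S$ in $\Gamma$ is reductive. By the Jacobson--Morozov theorem there is a homomorphism $\varphi$ from $SL_2$ to this centralizer which sends $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ to $A_u$. It is trivial if $A_u=1$. Consider the homomorphism
$$
T_A:=S_c\times(\R/2\pi\Z)\longrightarrow\Gamma,\qquad (t,\theta)\longmapsto t\,\varphi\big(\mathrm{diag}(e^{i\theta},e^{-i\theta})\big).
$$
After conjugating $A$ we may assume that its image lies in $K$. Let $\nu$ be the Haar measure of $T_A$ and put
$$
\mu_A:=(1+\cos\theta)\,\nu .
$$
This is a probability measure. We use the same symbol for its image in $K$, and we regard functions on $K$ as functions on $T_A$.

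\begin{lemma}\label{lem:measure}
Let $T'\subset T_A$ be an open subgroup of index $N$, and let $E$ be a representation of $\Gamma$ with character $\chi_E$. Then
$$
\int_{T'}\chi_E\,d\mu_A=\frac1N\dim E^{A^N}.
$$
In particular $\mu_A(T')=1/N$ and $\int\chi_E\,d\mu_A=\dim E^A$.
\end{lemma}

\begin{proof}
We have $T'=S'_c\times(\R/2\pi\Z)$, where $S'_c$ is the maximal compact subgroup of a closed subgroup $S'\subset S$ of index $N$. The Zariski closure of the group generated by $A_s^N$ lies in $S'$ and has index at most $N$ in $S$, so it equals $S'$.

Let $w_a$ be the multiplicity of the weight $a$ in the $SL_2$-module $E^{S'}$. Then $N$ times the integral equals $w_0+\frac12(w_1+w_{-1})=w_0+w_1$. This is the number of irreducible summands of $E^{S'}$, which is the dimension of the subspace of $E^{S'}$ fixed by $A_u^N$.
\end{proof}

Put $\mu:=\sum_i\mu_{A_i}$. For a continuous function $x:K\to[0,1]$ define
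$$
e(x):=2g-2+\int_K(1-x)\,d\mu,\qquad I(x):=\int_Kx(1-x)\,d\mu .
$$
Suppose that $x=\chi_E/\dim E$ is the \emph{normalized character} of a representation $E$. Then \eqref{eq:EP} and Lemma~\ref{lem:measure} give
\begin{equation}\label{eq:scott}
e(x)=\frac{h^1(E)-2\dim E^\Gamma}{\dim E}\geq-\frac{2\dim E^\Gamma}{\dim E}.
\end{equation}

For a projective representation $V$ of $\Gamma$ of dimension $n$, let $y_V$ be the normalized character of $\End V$. Thus $y_V(\gamma)=|\tr B|^2/n^2$, where $B$ is a unitary operator on $V$ representing $\gamma$. We have $y_{V'\otimes V''}=y_{V'}y_{V''}$. If $V$ is irreducible, then
\begin{equation}\label{eq:ea}
e(y_V)=\frac{a(V)-2}{n^2}\geq-\frac2{n^2}.
\end{equation}

\subsection{Lower bounds}
We use Hurwitz's constant in the following form.

\begin{lemma}\label{lem:trunc}
Let $\psi$ be a homomorphism of $\Gamma$ which is nontrivial on $\Gamma^0$. Let $N_1,\ldots,N_q\in\{1,\ldots,100\}$ be such that $\psi(A_i)^{N_i}=1$ whenever $N_i<100$. Then
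$$
2g-2+\sum_{i=1}^q\Big(1-\frac1{N_i}\Big)\geq\frac1{42}.
$$
\end{lemma}

\begin{proof}
Otherwise we are in case (ii) or (iii) of Lemma~\ref{lem:hurwitz}. If no $N_i$ equals $100$, then the image of $\pi$ in $\psi(\Gamma)$ is a quotient of $\Delta$. If some $N_i$ equals $100$, the lists show that this image is cyclic or is generated by two elements of order at most $2$. In every case the image is virtually abelian. This is impossible, since it is Zariski dense in $\psi(\Gamma)$, whose identity component is a nontrivial semisimple group.
\end{proof}

The next bound will handle groups of bounded dimension.

\begin{proposition}\label{prop:nbhd}
Every compact Lie group $L$ has an open neighborhood $\mathcal O$ of the identity, depending only on $L$, with the following property. Let $\psi:\Gamma\to L_\C$ be nontrivial on $\Gamma^0$, with $\psi(K)\subset L$, and put $Z=\{\gamma\in K\mid\psi(\gamma)\notin\mathcal O\}$. Then
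$$
2g-2+\mu(Z)\geq 1/42 .
$$
\end{proposition}

\begin{proof}
Fix a bi-invariant metric on $L$. Let $\mathcal O$ be the open ball of radius $\varrho$ about the identity, where $1000\varrho$ is less than the injectivity radius. Let $T\subset L$ be the image of $T_{A_i}$.

$\bullet$ If $T\cap\mathcal O=\{1\}$, then $T$ is finite, say of order $N$. Hence $\psi\circ\varphi$ is trivial and $\psi(A_i)$ has order $N$. By Lemma~\ref{lem:measure}, $\mu_{A_i}(Z)=1-1/N$. We put $N_i=\min(N,100)$.

$\bullet$ Otherwise, a power of a nontrivial element of $T\cap\mathcal O$ gives an element $\gamma\in T$ whose distance to the identity lies between $2\varrho$ and $3\varrho$. The sets $\gamma^a\mathcal O$ with $0\leq a<200$ are disjoint, so the preimage of $\mathcal O$ in $T_{A_i}$ has $\nu$-measure at most $1/200$. Since $\mu_{A_i}\leq2\nu$, we get $\mu_{A_i}(Z)\geq1-1/100$. We put $N_i=100$.

In both cases $\mu_{A_i}(Z)\geq1-1/N_i$, and Lemma~\ref{lem:trunc} applies.
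\end{proof}

For groups of large dimension we need a different bound.

\begin{definition}
Let $0<\delta\leq1$. A representation $E$ of $\Gamma$ is \emph{$\delta$-admissible} if it is nontrivial on $\Gamma^0$, its character is nonnegative on $K$, and $\codim E^A\geq\delta\dim E$ for every $A\in\Gamma$ which acts nontrivially on $E$.
\end{definition}

The centralizer of a nonscalar $d\times d$ matrix has codimension at least $2(d-1)\geq d$. So if $V$ is a projective representation of dimension $d$ which is nontrivial on $\Gamma^0$, then $\End V$ is $1/d$-admissible.

\begin{proposition}\label{prop:idem}
There is an absolute constant $c_1\in(0,10^{-5})$ with the following property. If $x$ is the normalized character of a $\delta$-admissible representation $E$ and $I(x)\leq c_1\delta$, then $e(x)\geq1/50$.
\end{proposition}

\begin{proof}
Put $\ell=\sqrt{1-x}$. For a $K$-invariant Hermitian form on $E$ we have $\|\gamma-1\|^2=2\,\ell(\gamma)^2\dim E$. Hence
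$$
\ell(\gamma\gamma')\leq\ell(\gamma)+\ell(\gamma'),\qquad \ell(\gamma^{-1})=\ell(\gamma).
$$
Fix $A=A_i$, and put $f_i=\int x\,d\mu_A$ and $\varepsilon_i=\int x(1-x)\,d\mu_A$, so that $\varepsilon_i\leq c_1\delta$. We will find $N_i\leq100$ such that
\begin{equation}\label{eq:fi}
f_i\leq1/N_i+3\varepsilon_i
\end{equation}
and such that $A^{N_i}$ acts trivially on $E$ if $N_i<100$. If $f_i\leq1/100$ we take $N_i=100$. So assume that $f_i>1/100$.

Let $\mathcal B=\{t\in T_A\mid\ell(t)<0.1\}$. Outside $\mathcal B$ we have $x\leq100\,x(1-x)$. Therefore
$$
\mu_A(\mathcal B)\geq f_i-100\varepsilon_i\geq1/200,\qquad \nu(\mathcal B)\geq1/400 .
$$
Suppose that $0.3\leq\ell(t)\leq0.6$ for some $t\in T_A$. On $t\mathcal B$ we then have $0.2\leq\ell\leq0.7$, and so $x(1-x)\geq1/50$. Choose an absolute constant $b>0$ such that $1+\cos\theta\geq b$ outside a set of $\nu$-measure $1/800$. We obtain $\varepsilon_i\geq b/(50\cdot800)$, which is impossible if $c_1$ is small enough.

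Thus $\ell$ takes no value in $[0.3,0.6]$ on $T_A$, and so $T'=\{\ell<0.3\}$ is an open subgroup. It contains $\mathcal B$, so its index $N$ is at most $200$. We have $x>0.91$ on $T'$, and $1-x>0.36$ outside $T'$. Hence
$$
\int_{T'}(1-x)\,d\mu_A\leq2\varepsilon_i,\qquad\int_{T_A\setminus T'}x\,d\mu_A\leq3\varepsilon_i .
$$
The second inequality gives $f_i\leq1/N+3\varepsilon_i$. By Lemma~\ref{lem:measure}, the first gives
$$
\frac{\codim E^{A^N}}{\dim E}\leq2N\varepsilon_i\leq400c_1\delta<\delta,
$$
so $A^N$ acts trivially on $E$. We take $N_i=\min(N,100)$.

Adding the inequalities \eqref{eq:fi} and using Lemma~\ref{lem:trunc}, we get $e(x)\geq1/42-3I(x)\geq1/50$.
\end{proof}

Put $c_2:=c_1/36$. The following comparison principle is our main tool.

\begin{corollary}\label{cor:compare}
Let $x$ be the normalized character of a $\delta$-admissible representation, and let $y:K\to[0,1]$ be continuous. Suppose that, for some $0\leq\varepsilon\leq c_2\delta$, we have $e(x)\geq-\varepsilon$ and
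\begin{equation}\label{eq:compare}
y\leq x-\tfrac19\,x(1-x)+\varepsilon(1-x)\qquad\text{on }K.
\end{equation}
Then $e(y)\geq c_2\delta$.
\end{corollary}

\begin{proof}
Integrating \eqref{eq:compare} and using $2g-2\geq-2$ gives
$$
e(y)\geq(1-\varepsilon)e(x)-2\varepsilon+\tfrac19I(x).
$$
If $I(x)\leq c_1\delta$, the right-hand side is at least $1/100-2\varepsilon\geq c_2\delta$, by Proposition~\ref{prop:idem}. Otherwise it is at least $c_1\delta/9-3\varepsilon\geq c_2\delta$.
\end{proof}

\section{Characters of simple groups}\label{sec:char}

Let $\g$ be a simple Lie algebra and let $L$ be the automorphism group of its compact real form. Every $\gamma\in L$ can be written as $\gamma=b\sigma$, where $b\in L^0$ and $\sigma$ is a diagram automorphism with respect to a fixed pinning. For a dominant weight $\lambda$, let $v_\lambda$ be a unit highest weight vector of the irreducible module $V_\lambda$, and put
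$$
\phi_\lambda(h):=|\langle hv_\lambda,v_\lambda\rangle|^2,\qquad h\in L^0 .
$$
This does not depend on the lift of $h$ to the universal cover. We have $0\leq\phi_\lambda\leq1$ and $\phi_{\lambda+\lambda'}=\phi_\lambda\phi_{\lambda'}$.

If $\sigma\lambda=\lambda$, then $\sigma$ acts unitarily on $V_\lambda$ fixing $v_\lambda$, so $\gamma$ acts projectively on $V_\lambda$. In this case we say that $\gamma$ fixes $\lambda$, and we write $y_\lambda(\gamma)=y_{V_\lambda}(\gamma)$. By Schur's lemma, the normalized trace of $\gamma$ is the average over $h$ of $\langle\gamma hv_\lambda,hv_\lambda\rangle$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{eq:coherent}
y_\lambda(\gamma)\leq\int_{L^0}\phi_\lambda\big(h^{-1}b\,\sigma(h)\big)\,dh .
\end{equation}

\subsection{A fixed Lie algebra}
It is well known that normalized characters tend to zero away from the center. We need this uniformly, and on all components of $L$.

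\begin{proposition}\label{prop:fixed}
Let $\mathcal O$ be an open neighborhood of the identity in $L$ and let $\varepsilon>0$. For all but finitely many $\lambda$, we have $y_\lambda(\gamma)\leq\varepsilon$ for every $\gamma\in L\setminus\mathcal O$ which fixes $\lambda$.
\end{proposition}

\begin{proof}
Fix $\sigma$. The dominant weights fixed by $\sigma$ are the nonnegative integer combinations of finitely many nonzero $\sigma$-invariant dominant weights $\omega$. By \eqref{eq:coherent}, it is enough to show, for each $\omega$, that the continuous functions
$$
b\sigma\longmapsto\int_{L^0}\phi_\omega\big(h^{-1}b\,\sigma(h)\big)^a\,dh
$$
tend to zero uniformly on the compact set $L^0\sigma\setminus\mathcal O$ as $a\to\infty$. They decrease with $a$, so by Dini's theorem pointwise convergence suffices.

Suppose that $\phi_\omega(h^{-1}b\,\sigma(h))=1$ for all $h$. Then every $hv_\omega$ is an eigenvector of $\gamma=b\sigma$, and the eigenvalue is constant by connectedness. So $\gamma$ is scalar on $V_\omega$, which forces $\gamma=1$. For $\gamma\neq1$, the real analytic function $h\mapsto\phi_\omega(h^{-1}b\,\sigma(h))$ is therefore less than $1$ almost everywhere, and the result follows.
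\end{proof}

\subsection{Classical Lie algebras of large rank}
Now let $\g$ be $\mathfrak{sl}_m$, $\mathfrak{sp}_m$ or $\mathfrak{so}_m$, with $m>8$ and natural module $\C^m$. Let $H\subset U(m)$ be the corresponding connected compact matrix group. With the exception of the outer automorphisms of $\mathfrak{sl}_m$, every $\gamma\in L$ is conjugation by some $B\in U(m)$, and we put
$$
x(\gamma):=|\tr B|^2/m^2 .
$$
For the outer automorphisms of $\mathfrak{sl}_m$ we put $x(\gamma):=0$.

\begin{proposition}\label{prop:classical}
There is an absolute constant $m_0$ with the following property. Let $m\geq m_0$, and suppose that $V_\lambda$ is not trivial and is neither $\C^m$ nor its dual. Then, at every element of $L$ which fixes $\lambda$,
$$
y_\lambda\leq x-\tfrac19\,x(1-x)+2m^{-3/2}(1-x).
$$
\end{proposition}

\begin{proof}
Throughout the proof $m$ is sufficiently large, and $\E$ denotes the average over $h\in H$. Let $e_1,\ldots,e_m$ be the usual orthonormal basis of weight vectors, and put $l=\lfloor m/2\rfloor$. In the orthogonal and symplectic cases $e_a$ is paired with $e_{m+1-a}$. Let $\Delta_j$ be the leading principal $j\times j$ minor.

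\emph{Step 1: reduction to minors.} If the fundamental weight $\omega_j$ is not a spin weight, then $\phi_{\omega_j}=|\Delta_j|^2$. For the spin weight $\omega_l$ we have $\phi_{\omega_l}=|\Delta_l|$. For $\mathfrak{so}_{2l}$, the other spin weight is obtained by exchanging $e_l$ and $e_{l+1}$. This exchange induces $\sigma$, and $\phi_{\omega_{l-1}+\omega_l}=|\Delta_{l-1}|^2$. For $\mathfrak{sl}_m$, the function $|\Delta_{m-j}|$ is the modulus of the trailing $j\times j$ minor, and a permutation of the basis turns it into $|\Delta_j|$.

Assume, until Step 6, that $\gamma$ is conjugation by $B\in U(m)$, and put $B_h=h^{-1}Bh$. We drop factors from $\phi_\lambda$ in \eqref{eq:coherent}, and relabel the basis as above if necessary. This gives
\begin{equation}\label{eq:minor}
y_\lambda(\gamma)\leq\E\,|\Delta_j(B_h)|^{2r/j},
\end{equation}
where one of the following holds:
$$
2\leq j\leq l\ \text{ and }\ r=j;\qquad j=l\ \text{ and }\ r=l/2;\qquad j=1\ \text{ and }\ r=2 .
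$$
The last case is used when $\lambda=a\omega_1$ with $a\geq2$. For $\mathfrak{sl}_m$ it is also used, together with the Cauchy--Schwarz inequality, when $\lambda=a\omega_1+a'\omega_{m-1}$ with $a+a'\geq2$.

\emph{Step 2: reduction to one column.} Let $P$ be the orthogonal projection onto the span of $e_1,\ldots,e_j$. Hadamard's inequality gives
$$
|\Delta_j(B_h)|^2\leq\prod_{a=1}^j\|PB_he_a\|^2 .
$$
The factors are identically distributed, because every permutation of the lines $\C e_1,\ldots,\C e_j$ is induced by an element of $H$. By \eqref{eq:minor} and H\"older's inequality,
\begin{equation}\label{eq:column}
y_\lambda(\gamma)\leq\E X^r,\qquad\text{where } X:=\|PB_he_1\|^2\in[0,1].
\end{equation}
Write $B_he_1=ze_1+w$ with $w\perp e_1$, and put $s=|z|^2$. Then $\|w\|^2=1-s$ and $X=s+\|Pw\|^2$.

\emph{Step 3: concentration.} Put
$$
\chi=\frac{\tr B}{m},\qquad t=m^{-9/20},\qquad\beta=\Big(\sqrt{j/(m-1)}+t\Big)^2,
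$$
so that $x=|\chi|^2$. Let $\mathcal G\subset H$ be the set where $|z-\chi|\leq t$ and $\|Pw\|^2\leq\beta(1-s)$. We claim that $H\setminus\mathcal G$ has measure at most $m^{-3}$.

The function $z$ is $2$-Lipschitz with mean $\chi$, so Theorem~\ref{thm:conc} applies to the first condition. For the second, let $H'$ be the stabilizer of $e_1$ in $H$. It is a group of the same type as $H$. It acts irreducibly on a subspace of dimension at least $m-2$ containing $e_2,\ldots,e_j$, and trivially on the orthogonal complement. Replacing $h$ by $hh'$ with $h'\in H'$ leaves $z$ unchanged and replaces $w$ by $h'^{-1}w$. The function $h'\mapsto\|Ph'^{-1}w\|$ is $\|w\|$-Lipschitz, and its mean square is at most
$$
\frac{j-1}{m-2}\,\|w\|^2\leq\frac{j}{m-1}\,\|w\|^2 .
$$
So Theorem~\ref{thm:conc} for $H'$ applies to the second condition. Since $mt^2=m^{1/10}$, the claim follows.

On $\mathcal G$ we have $X^r\leq\Psi(s)$, where $\Psi(s):=(s+\beta(1-s))^r$. The function $\Psi$ is convex, $\Psi(1)=1$, and
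\begin{equation}\label{eq:Psi}
\Psi(s)\leq\big(s+5m^{-9/10}\big)^2\qquad\text{for }0\leq s\leq1/3 .
\end{equation}
Indeed, if $j\leq m^{1/10}$, then $\beta\leq5m^{-9/10}$ and $r\geq2$. If $j>m^{1/10}$, then $\beta\leq3/5$ and $r\geq m^{1/10}/2$, so that $\Psi(s)\leq(11/15)^r\leq m^{-3}$.

\emph{Step 4: the case $x\leq1/4$.} On $\mathcal G$ we have $s\leq(\sqrt x+t)^2\leq\frac65x+6t^2\leq1/3$. By \eqref{eq:column} and \eqref{eq:Psi},
$$
y_\lambda\leq\big(\tfrac65x+11m^{-9/10}\big)^2+m^{-3}\leq3x^2+m^{-3/2}\leq\tfrac34x+m^{-3/2}.
$$
This implies the required inequality.

\emph{Step 5: the case $x\geq1/4$.} On $\mathcal G$ we have $s\geq1/5$. By \eqref{eq:Psi}, $\Psi(1/5)\leq1/10$, so convexity gives $1-\Psi(s)\geq\frac98(1-s)$ on $\mathcal G$. Hence
\begin{equation}\label{eq:near1}
1-y_\lambda\geq\frac98\int_{\mathcal G}(1-s)\,dh .
\end{equation}
Let $B_0=B-\chi\cdot1$, so that $\|B_0\|^2=m(1-x)$. Then $1-s\leq\|B_0he_1\|^2\leq m(1-x)$, and so
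$$
\int_{H\setminus\mathcal G}(1-s)\,dh\leq m^{-2}(1-x).
$$
Moreover $z-\chi=\tr(B_0\,h\Pi h^{-1})$, where $\Pi$ is the orthogonal projection onto $\C e_1$. As an $H$-module, the space of traceless matrices is irreducible or is the sum of two non-isomorphic irreducible modules, and each summand has dimension at least $m^2/3$. The Schur orthogonality relations give
$$
\E s=x+\E|z-\chi|^2\leq x+\frac{3\|B_0\|^2}{m^2}=x+\frac3m(1-x).
$$
Substituting in \eqref{eq:near1}, we get
$$
1-y_\lambda\geq\frac98\Big(1-\frac3m-\frac1{m^2}\Big)(1-x)\geq\frac{10}9(1-x).
$$
Thus $y_\lambda\leq x-\frac19(1-x)$, which again implies the required inequality.

\emph{Step 6: outer automorphisms of $\mathfrak{sl}_m$.} Here $\sigma(h)=J\bar hJ^{-1}$, where $J$ is antidiagonal with entries $\pm1$. Put $B_h=h^{-1}b\,\sigma(h)$, with $b$ lifted to $H$.

Suppose first that $\lambda$ involves some $\omega_j$ with $2\leq j\leq l$, and put $r=j$. By \eqref{eq:coherent} and the inequalities of Hadamard and H\"older, $y_\lambda(\gamma)\leq\E\|PB_he_a\|^{2r}$ for some $a\leq j$. The vector $\sigma(h)e_a$ depends only on $he_{m+1-a}$, and $m+1-a>j$. So if $h'$ lies in the copy of $SU(m-1)$ which fixes $e_{m+1-a}$, then $B_{hh'}e_a=h'^{-1}B_he_a$. As in Step 3, we find that $\|PB_he_a\|^2\leq\beta$ outside a set of measure $m^{-3}$. By \eqref{eq:Psi},
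$$
y_\lambda(\gamma)\leq\Psi(0)+m^{-3}\leq m^{-3/2}.
$$

Since $\sigma\lambda=\lambda$, the only other possibility is that $\lambda$ is a multiple of $\omega_1+\omega_{m-1}$. Then $y_\lambda(\gamma)\leq\E|\langle B_he_a,e_a\rangle|^4$ for $a=1$ or $a=m$. The same argument applies, with $j=1$, $r=2$ and $P$ the projection onto $\C e_a$.
\end{proof}

\section{Accessory parameters of non-classical local systems}\label{sec:acc}

\subsection{Tensor products}
We begin with tensor decompositions that are preserved by the whole monodromy group.

\begin{proposition}\label{prop:tensor}
There are absolute constants $c_3>0$ and $n_3$ with the following property. In the setting of Section~\ref{sec:measures}, let $V'$ and $V''$ be irreducible projective representations of $\Gamma$. Suppose that $\dim V''\leq\dim V'$ and that $V''$ is nontrivial on $\Gamma^0$. If $n:=\dim V'\dim V''\geq n_3$, then
$$
e(y_{V'\otimes V''})\geq c_3/\sqrt n .
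$$
\end{proposition}

\begin{proof}
Write $y'=y_{V'}$, $y''=y_{V''}$, $y=y'y''$ and $d=\dim V''\leq\sqrt n$. We have
\begin{equation}\label{eq:product}
e(y)=e(y')+\int y'(1-y'')\,d\mu=e(y'')+\int y''(1-y')\,d\mu .
\end{equation}
Since $y''(1-y'')\leq y'(1-y'')+y''(1-y')$, it follows that
\begin{equation}\label{eq:I}
I(y'')\leq2e(y)-e(y')-e(y'').
\end{equation}
Put $d_0=8/c_1$.

$\bullet$ Suppose that $d\geq d_0$. If $I(y'')\leq c_1/d$, then $e(y)\geq e(y'')\geq1/50$ by Proposition~\ref{prop:idem}. Otherwise \eqref{eq:I} and \eqref{eq:ea} give
$$
e(y)\geq\frac{c_1}{2d}-\frac2{d^2}\geq\frac{c_1}{4d}\geq\frac{c_1}{4\sqrt n}.
$$

$\bullet$ Suppose that $d<d_0$. Let $Z$ be the set given by Proposition~\ref{prop:nbhd} for $L=PU(d)$ and the representation $V''$. There are finitely many possible values of $d$. By compactness, there is an absolute constant $\tau\in(0,1)$ such that $y''\leq1-\tau$ on $Z$. Hence $1-y\geq(1-\tau)(1-y')+\tau\mathbf 1_Z$, and so
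$$
e(y)\geq(1-\tau)e(y')+\frac\tau{42}\geq\frac\tau{42}-\frac{2d_0^2}{n^2}.
$$
This is at least $\tau/50$ for large $n$.
\end{proof}

Next we treat tensor factors which are permuted transitively.

\begin{proposition}\label{prop:transitive}
There are absolute constants $c_4>0$ and $n_4$ with the following property. Let $V$ be a Lie-irreducible projective local system of rank $n\geq n_4$. Suppose that $\g$ has $k\geq2$ simple ideals and that $\Gamma$ permutes them transitively. Then $e(y_V)\geq c_4/\sqrt n$.
\end{proposition}

\begin{proof}
The factors in \eqref{eq:tensor} have a common dimension $d\geq2$, and $n=d^k$. For $\gamma\in K$, let $y_j(\gamma)\in[0,1]$ be the normalized trace of $\gamma$ on $\End V_j$ if $\gamma$ fixes the index $j$, and let $y_j(\gamma)=0$ otherwise. A cycle of length $b\geq2$ contributes a factor of at most $d^{2-2b}\leq d^{-b}$ to the normalized trace of $\gamma$ on $\End V=\bigotimes_j\End V_j$. So if $\gamma$ moves exactly $f$ indices, then
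\begin{equation}\label{eq:cycles}
y_V(\gamma)\leq d^{-f}\prod_{\gamma(j)=j}y_j(\gamma).
\end{equation}
Put $d_1=2/c_2$.

$\bullet$ Suppose that $d\geq d_1$. Let $E=\bigoplus_j\End V_j$, whose normalized character is $x=\frac1k\sum_jy_j$. A nontrivial element of $\Gamma$ either moves an index or acts nontrivially on some $\End V_j$. So $E$ is $\delta$-admissible with $\delta=1/(kd)$. Since $\dim E^\Gamma=1$, we have $e(x)\geq-\varepsilon$ with $\varepsilon:=2/(kd^2)\leq c_2\delta$.

We check \eqref{eq:compare} using \eqref{eq:cycles}. If $f=0$, then $y_V\leq x^k\leq x^2$. If $f=k$, then $x=0$ and $y_V\leq d^{-k}\leq\varepsilon$. If $2\leq f<k$, then
$$
y_V\leq d^{-f}\,\frac{kx}{k-f}\leq(f+1)\,d^{-f}x\leq\tfrac34x .
$$
Corollary~\ref{cor:compare} gives $e(y_V)\geq c_2/(kd)$. This suffices, because $kd\leq2d^{k/2}=2\sqrt n$.

$\bullet$ Suppose that $d<d_1$. By choosing $n_4$ large we may assume that $k$ is as large as we wish. Let $W=\bigoplus_j\mathfrak{sl}(V_j)$. Its normalized character is $\xi=\frac1k\sum_j\xi_j$, where
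$$
\xi_j=\frac{d^2y_j-1}{d^2-1}\in\big[-\tfrac13,1\big]
$$
at the elements which fix $j$, and $\xi_j=0$ at the others. We take $E=W^{\otimes4}$ and $x=\xi^4$.

If $A\in\Gamma$ is nontrivial, then $\codim W^A\geq d$. Since $1-\xi^4\geq\frac12(1-\xi)$, Lemma~\ref{lem:measure} shows that $E$ is $\delta$-admissible with $\delta=1/(2kd)$. With respect to the Haar measure of $K^0$, the functions $\xi_j$ are independent, have mean zero and are bounded by $1$. Hence
$$
\frac{\dim E^\Gamma}{\dim E}\leq\int_{K^0}\xi^4\leq\frac3{k^2}.
$$
So $e(x)\geq-\varepsilon$ with $\varepsilon:=6/k^2$, and $\varepsilon\leq c_2\delta$ for large $k$.

The factor of \eqref{eq:cycles} belonging to the index $j$, which is $y_j$ or $1/d$, is at most $\exp(-(1-\xi_j)/2)$. Therefore $y_V\leq\exp(-k(1-\xi)/2)$. Where $\xi\geq1/2$ we have $\xi\geq\exp(-2(1-\xi))$, and so $y_V\leq\xi^{k/4}\leq x^2$. Where $\xi<1/2$ we have $y_V\leq\exp(-k/4)\leq\varepsilon(1-x)$. Thus \eqref{eq:compare} holds, and $e(y_V)\geq c_2/(2kd_1)$. This suffices, because $k\leq2^{k/2}\leq\sqrt n$.
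\end{proof}

\subsection{The main inequality}

\begin{Theorem}\label{thm:main}
There are absolute constants $c>0$ and $n_0$ with the following property. Let $V$ be a Lie-irreducible projective local system of rank $n\geq n_0$ on the complement of a finite set in a compact Riemann surface. If the Lie algebra $\g\subset\mathfrak{sl}(V)$ of its monodromy group is not classical, then
$$
a(V)\geq c\,n^{3/2}.
$$
\end{Theorem}

\begin{proof}
By \eqref{eq:ea} it is enough to show that $e(y_V)\geq c/\sqrt n$.

If $\Gamma$ has more than one orbit on the simple ideals of $\g$, we group the factors of \eqref{eq:tensor} into two $\Gamma$-stable sets and apply Proposition~\ref{prop:tensor}. If there is one orbit and $k\geq2$, we apply Proposition~\ref{prop:transitive}. So assume that $\g$ is simple and that $V=V_\lambda$. With the notation of Section~\ref{sec:char}, we may take $K\subset L$. Fix a large absolute constant $m_1\geq\max(m_0,4/c_2^2)$.

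$\bullet$ Suppose that $\g$ is isomorphic to $\mathfrak{sl}_m$, $\mathfrak{sp}_m$ or $\mathfrak{so}_m$ with $m\geq m_1$. Since $\g$ is not classical in $\mathfrak{sl}(V)$, Proposition~\ref{prop:classical} applies to $V$.

If $\g\cong\mathfrak{sl}_m$ and $\Gamma\neq\Gamma^0$, let $E$ be induced from the $\Gamma^0$-module $\End\C^m$. In this case the outer elements exchange the two summands of $E$. In all other cases let $E=\End\C^m$. Then $E$ is $1/m$-admissible, and its normalized character is the function $x$ of Proposition~\ref{prop:classical}. By \eqref{eq:scott}, $e(x)\geq-2/m^2$. Corollary~\ref{cor:compare}, with $\varepsilon=2m^{-3/2}\leq c_2/m$, gives $e(y_V)\geq c_2/m$.

For large $m$, Weyl's dimension formula shows that every nontrivial irreducible module other than $\C^m$ and its dual has dimension at least $\binom m2-1\geq m^2/4$. Hence $e(y_V)\geq c_2/(2\sqrt n)$.

$\bullet$ Otherwise $\g$ belongs to a finite list. Let $\mathcal O\subset L$ and $Z=K\setminus\mathcal O$ be as in Proposition~\ref{prop:nbhd}. By Proposition~\ref{prop:fixed}, $y_V\leq1/200$ on $Z$ once $n$ is large. Then
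$$
e(y_V)\geq2g-2+\frac{199}{200}\,\mu(Z)\geq\frac{199}{200}\cdot\frac1{42}-\frac2{200}\geq\frac1{100}.\qedhere
$$
\end{proof}

Because the theorem holds in every genus, we can remove the assumption of Lie-irreducibility by passing to a cover.

\begin{Theorem}\label{thm:general}
Let $V$ be an irreducible local system on $C\setminus D$ with algebraic monodromy group $G$. Let $U\subset V$ be an irreducible $G^0$-submodule of dimension $m\geq n_0$. Then either the derived group of $G^0$ acts on $U$ as $SL(U)$, $Sp(U)$ or $SO(U)$, or
$$
a(V)\geq c\,m^{3/2}.
$$
\end{Theorem}

\begin{proof}
The group $G$ is reductive. So the subalgebra $\mathcal A\subset\End V$ generated by $G^0$ is a product of matrix algebras, one of which is $\End U$. By Clifford's theorem, $G$ permutes these factors transitively. The stabilizer in $\pi$ of the factor $\End U$ defines a branched cover $p:C'\to C$. This stabilizer acts on $\End U$ by algebra automorphisms, which makes $U$ a Lie-irreducible projective local system on $C'\setminus p^{-1}(D)$. Its Lie algebra is the image of the derived algebra of $\mathrm{Lie}\,G$.

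The local system $\mathcal A=p_*\End U$ is a direct summand of $\End V$. Since $p$ is finite,
$$
a(V)\geq h^1(\mathcal A)=a(U).
$$
The result follows from Theorem~\ref{thm:main} applied to $U$.
\end{proof}

In each dimension there are finitely many irreducible subalgebras of $\mathfrak{sl}_m$ up to conjugacy. So, if the number of accessory parameters is bounded, only finitely many non-classical ones arise in Theorem~\ref{thm:general}. This applies to the rigid local systems. It also applies to all the local systems obtained from a given irreducible one on the sphere by middle convolutions and twists, since these operations preserve $a(V)$ \cite[Chapter 6]{K2}.

\begin{example}\label{ex:sharp}
The exponent $3/2$ is optimal. Let $m\geq5$, and let $A_1\in GL_m(\C)$ be diagonal with multiplicatively independent entries. Let $A_2=1+vw^t$, where $v$ and $w$ have no zero entries and $w^tv=0$, and let $A_3=(A_1A_2)^{-1}$. These matrices define a local system $U$ on the sphere with three punctures. The Lie algebra of its monodromy group contains the diagonal matrices and $vw^t$, so it is $\mathfrak{gl}_m$.

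Hence $V=\Lambda^2U$ is Lie-irreducible and non-classical, of rank $n=\binom m2$. On $V$ the operator $A_2-1$ has rank $m-1$, so the conjugacy class of $A_2$ in $GL(V)$ has dimension at most $2n(m-1)$. By \eqref{eq:a},
$$
a(V)\leq2+2n(m-1)\leq3n^{3/2}.
$$
\end{example}

\section{Monodromy groups of rigid local systems}\label{sec:rigid}

An irreducible representation is \emph{primitive} if it has no decomposition into two or more nonzero direct summands which are permuted by the group.

\begin{Theorem}\label{thm:rigid}
There is an absolute constant $n_1$ with the following property. Let $V$ be an irreducible rigid local system of rank $n\geq n_1$ on $\PP^1\setminus D$, with algebraic monodromy group $G$. Then one of the following holds.
\begin{itemize}
\item[(i)] $V=p_*V'$, where $p:\PP^1\to\PP^1$ has degree at least $2$ and $V'$ is an irreducible rigid local system.
\item[(ii)] The image of $G$ in $PGL(V)$ is finite.
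\item[(iii)] $V=U\otimes F$ as a local system, the derived group of $G^0$ is $SL(U)$, $Sp(U)$ or $SO(U)$, the rank of $F$ is at most $6$, and the projective monodromy group of $F$ is trivial, $\mathfrak A_4$, $\mathfrak S_4$ or $\mathfrak A_5$.
\end{itemize}
\end{Theorem}

\begin{proof}
If $V$ is not primitive, then $V=p_*V'$ for a branched cover $p:C'\to\PP^1$ of degree at least $2$ and an irreducible local system $V'$. Since $p_*\End V'$ is a direct summand of $\End V$, we have $a(V')=0$. The trivial summand of $\End V'$ then shows that $C'$ has genus $0$. This is (i).

Assume from now on that $V$ is primitive and that the image $\Gamma$ of $G$ in $PGL(V)$ is infinite. By Clifford's theorem, $V$ is isotypic as a $G^0$-module. So $V=U\otimes F$, where $G^0$ acts irreducibly on $U$ and trivially on $F$, and $\Gamma\subset PGL(U)\times PGL(F)$. The group $\Gamma^0$ is semisimple and nontrivial, and $U$ is Lie-irreducible. The image $\Phi$ of $\Gamma$ in $PGL(F)$ is finite, irreducible and primitive. As $\pi$ is free, $U$ and $F$ lift to local systems whose tensor product is $V$.

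Put $m=\dim U$, $d=\dim F$ and $x=y_U$. Since $x\geq y_V$, rigidity and \eqref{eq:ea} give
$$
e(x)\leq e(y_V)<0 .
$$

$\bullet$ \emph{The factor $U$.} For large $n$, Proposition~\ref{prop:tensor} excludes $m\leq d$. So $m>\sqrt n$, and we may assume that $m$ is large. Since $e(x)<0$ we have $a(U)<2$. By Theorem~\ref{thm:main}, the Lie algebra of $\Gamma$ is classical in $\mathfrak{sl}(U)$.

$\bullet$ \emph{A first bound for $d$.} Proposition~\ref{prop:idem} gives $I(x)>c_1/m$. On the other hand, \eqref{eq:product} and \eqref{eq:I} hold for any two factors, so $I(x)\leq2/m^2+2/d^2$. For $m\geq4/c_1$ we conclude that
\begin{equation}\label{eq:d}
d\leq2\sqrt{m/c_1}.
\end{equation}

$\bullet$ \emph{Elements acting nontrivially on $F$.} Let $\widetilde\Phi$ be the preimage of $\Phi$ in the unitary group of $F$, for an invariant Hermitian form. Any two elements of $\widetilde\Phi$ at distance less than $1/2$ from the identity commute. Indeed, after multiplication by scalars close to $1$ their determinants are roots of unity. They then generate a finite group, and Lemma~\ref{lem:jordan} applies. These elements therefore generate an abelian normal subgroup of $\widetilde\Phi$, which consists of scalars by primitivity.

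Let $Z\subset K$ be the set of elements with nontrivial image in $\Phi$. For $\gamma\in Z$, choose a representative $B\in\widetilde\Phi$ with $\tr B\geq0$. Then
$$
\tfrac14\leq\|B-1\|^2=2d\big(1-\sqrt{y_F(\gamma)}\big)\leq2d\big(1-y_F(\gamma)\big).
$$
By \eqref{eq:product} we have $\int x(1-y_F)\,d\mu\leq2/m^2$, and so
\begin{equation}\label{eq:Z}
\int_Zx\,d\mu\leq\frac{16d}{m^2}.
\end{equation}

$\bullet$ \emph{The group $\Phi$.} Let $N_i$ be the order of the image of $A_i$ in $\Phi$, and let $\kappa=-2+\sum_i(1-1/N_i)$. The preimage of $K\setminus Z$ in $T_{A_i}$ is an open subgroup of index $N_i$. So Lemma~\ref{lem:measure} and \eqref{eq:Z} give
$$
0>e(x)\geq\kappa+\sum_{i=1}^q\frac{\codim(\End U)^{A_i^{N_i}}}{N_i\,m^2}-\frac{16d}{m^2}.
$$
By \eqref{eq:d}, the last term is $O(m^{-3/2})$. If $\kappa>0$, then $\kappa\geq1/42$, which is a contradiction for large $m$.

If $\kappa=0$, then all $N_i\leq6$ and the group $\Delta$ of Lemma~\ref{lem:hurwitz} is virtually abelian. The projective monodromy group of $U$ is not virtually abelian, so some $A_i^{N_i}$ is nontrivial in $PGL(U)$. The sum is then at least $1/(6m)$, which is again a contradiction for large $m$.

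Hence $\kappa<0$. By Lemma~\ref{lem:hurwitz}, the group $\Phi$ is cyclic, dihedral, $\mathfrak A_4$, $\mathfrak S_4$ or $\mathfrak A_5$. A cyclic normal subgroup of $\Phi$ has abelian preimage in $\widetilde\Phi$, so it is trivial by primitivity. This leaves the trivial group, $\mathfrak A_4$, $\mathfrak S_4$ and $\mathfrak A_5$, whose irreducible projective representations have dimension at most $6$. This is (iii).
\end{proof}

\begin{example}
The restriction on the rank is needed in Theorems~\ref{thm:main} and \ref{thm:rigid}. Besides the $G_2$ systems of \cite{DR}, consider the projective local system $U$ of rank $2$ given by $PSL_2(\Z)$. Its three local monodromies are an element of order $2$, an element of order $3$ and a unipotent element. Their centralizers have dimensions $8$, $6$, $4$ on $\mathrm{Sym}^3U$, and $13$, $9$, $5$ on $\mathrm{Sym}^4U$. In both cases these add up to $n^2+2$. So both systems are rigid and Lie-irreducible, and their Lie algebra $\mathfrak{sl}_2$ is not classical in $\mathfrak{sl}_4$ or in $\mathfrak{sl}_5$.
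\end{example}

\end{document}
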